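\documentclass{article}
\usepackage{amssymb}
\usepackage{amsfonts}
\usepackage{amsmath}
\usepackage{hyperref}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{theorem}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{The $p$-rank in $\ell$-adic Towers of Curves and Ordinary Modular Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
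\tableofcontents

\section{Introduction}

In 1982 M. Raynaud (\cite{Ra82}) proved that the bundle of locally exact differentials on a curve of characteristic $p$ has a theta divisor. This is the main source of lower bounds for the $p$-rank of covers of degree prime to $p$. For covers whose group is a $p$-group, the Deuring--Shafarevich formula computes the $p$-rank. For groups of order prime to $p$ there is no such formula, and even the generic curve has non-ordinary \'{e}tale covers (\cite{Ra00}).

In \cite{Ta}, A. Tamagawa extends Raynaud's method to tame covers and determines the growth of the $p$-rank along certain sequences of abelian covers. These arguments use the fact that the characters of an abelian Galois group are points of an algebraic family of line bundles. They do not apply directly to the towers obtained by adding $\ell^n$-level structure to a family of abelian varieties. The Galois group of such a tower is a semisimple $\ell$-adic Lie group, and each of its open subgroups has finite abelianization.

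The growth of other invariants in these towers has been studied in detail: see A. Cadoret and Tamagawa (\cite{CT}) for the genus and the gonality, and B. Poonen (\cite{Po}) for the gonality of modular curves in characteristic $p$. The $p$-rank of towers is also of interest in coding theory (cf. \cite{Be}, 6.3). As far as we know, it had not been proved that the $p$-rank is unbounded in these towers, or even that it is ever positive. For modular curves of $\ell$-power level this can be seen from forms with complex multiplication, but only if $p$ splits in an imaginary quadratic field unramified outside $\ell$. There is no such field when $\ell\equiv 1 \pmod 4$.

We prove that the $p$-rank grows exponentially with $n$ in every $\ell$-adic tower whose Lie algebra is not solvable. We need some notation. Let $\ell\neq p$ be primes, let $U$ be a smooth geometrically connected curve over a finite field $\F_q$ of characteristic $p$, and let
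\begin{equation*}
\rho:\pi_1(U)\rightarrow GL_m(\Z_\ell)
\end{equation*}
be a continuous representation. The kernel of $\rho \bmod \ell^n$ on $\pi_1(U_{\Fb})$ defines a connected cover of $U_{\Fb}$. Let $X_n$ be its smooth compactification and $\gamma(X_n)$ the $p$-rank of $X_n$. Let $\g$ be the Lie algebra of $\rho(\pi_1(U_{\Fb}))$, and let $\s$ be the quotient of $\g$ by its solvable radical. We write $d$ for the dimension of $\s$ and $r$ for its absolute rank. Thus $(d+r)/2$ is the dimension of a Borel subalgebra of $\s\otimes\overline{\Q}_\ell$. Our main result (Theorem \ref{main} and Corollary \ref{abelian}) is:

\begin{theorem}\label{intro1}
Assume that $\g$ is not solvable. There is a constant $c>0$ such that, for all large $n$,
\begin{equation*}
\gamma(X_n)\geq c\,\ell^{nr/2}.
\end{equation*}
If Frobenius elements act semisimply on $\s$, and in particular if $\rho$ is the Tate module of an abelian scheme with infinite geometric monodromy, then
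\begin{equation*}
\gamma(X_n)\geq c\,\ell^{n(d+r)/2}.
\end{equation*}
\end{theorem}

The hypothesis on $\g$ cannot be dropped (Remark \ref{fermat}). For an abelian scheme the genus of $X_n$ is $O(\ell^{nd})$, so the $p$-rank is at least a fixed power of the genus, with exponent larger than $1/2$.

The proof rests on the presence of a Frobenius conjugacy class whose number of occurrences is $p$-adically non-zero (Proposition \ref{class}). On a modular curve the supersingular points provide one, because they form a finite non-empty set that is stable under isogeny. This property of the supersingular locus is the basis of J-P. Serre's description of $(\mathrm{mod}\ p)$ Hecke eigensystems (\cite{Se}), and of Y. Ihara's curves with many points (\cite{Ih}). On a general complete curve we use instead the finite set where a Newton polygon jumps. On an affine curve a count of points suffices.

We then isolate this class from all the others, and compute its Fourier transform by the orbit method and stationary phase. The result is a $p$-adic unit for many characters, and this prevents the corresponding Artin $L$-functions from being trivial modulo $p$. Detecting non-vanishing modulo $p$ in an $\ell$-adic tower through a measure on the Galois group is an idea familiar from W. Sinnott's proof (\cite{Si}) of a theorem of L. Washington.

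For the modular curves $X(\ell^n)$, Theorem \ref{intro1} gives $\gamma\geq c\,\ell^{2n}$ for all $p\neq\ell$. The supersingular points also give bounds for two families that are not covered by that theorem (Theorems \ref{prime} and \ref{X0}):

\begin{theorem}\label{intro2}
Let $p\geq 5$.
\begin{enumerate}
\item For all primes $\ell$ outside a set having $O_p(\sqrt{x})$ elements up to $x$,
\begin{equation*}
\gamma(X(\ell))\geq \frac{(\ell-1)^2}{16p+12}-(\ell-1).
\end{equation*}
\item If $\ell\not\equiv 0,\pm1\pmod p$, there is $c>0$ such that $\gamma(X_0(\ell^n))\geq c\,\ell^{n/2}/n$ for all large $n$.
\end{enumerate}
\end{theorem}

These results settle the question of unboundedness, but they fall short of the expected order of growth. One expects the $p$-rank of a modular curve to be a positive proportion of its genus, and we do not prove this. For $X(\ell^n)$ and $X(\ell)$ we reach the power $2/3$ of the genus. We obtain nothing for $X_0(N)$ with $N$ squarefree.

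\bigskip

Section 2 expresses the $p$-rank of a Galois cover in terms of Artin $L$-functions. Section 3 contains the harmonic analysis, and does not involve curves. In Section 4 we find the Frobenius class mentioned above and prove the main theorem. Section 5 treats modular curves. Paragraph \ref{sec-prime} uses only Section 2 and Lemma \ref{uncertainty}. It shows the argument in its simplest form and can be read first.

\section{The $p$-rank and Artin $L$-functions}

\subsection{Basic definitions}

We fix an embedding $\overline{\Q}\subset\mathbb{C}$ and a prime $\p$ of $\overline{\Q}$ above $p$. We denote by $R$ the localization of $\Z[\mu_{\ell^\infty}]$ at $\p$. Since $p$ is unramified in $\Q(\mu_{\ell^\infty})$, the ring $R$ is a discrete valuation ring with uniformizer $p$. It contains $1/\ell$.

Let $C$ be a smooth projective geometrically connected curve over $\F_q$. Its \textit{$p$-rank} is $\gamma(C):=\dim_{\F_p}\mathrm{Jac}(C)[p](\Fb)$. It depends only on $C_{\Fb}$, and it does not decrease when $C$ is replaced by a cover. Let $P_C(u)=\prod_i(1-\alpha_iu)$ be the numerator of the zeta function of $C$. Then $\gamma(C)$ is the number of $\alpha_i$ that are units at $\p$ (cf. \cite{St}):
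\begin{equation}\label{manin}
\gamma(C)=\deg\,(P_C \bmod p).
\end{equation}

\subsection{Galois covers}

Let $C'\rightarrow C$ be a Galois cover with finite group $H$, where $C'$ is also smooth, projective and geometrically connected over $\F_q$. A point $x\in C(\F_{q^k})$ determines, up to simultaneous conjugation, an inertia group $I_x\subset H$ and a coset $F_{x,k}I_x$ of $q^k$-power Frobenius elements. For an irreducible complex representation $\sigma$ of $H$, with character $\chi_\sigma$, set:
\begin{equation*}
N_k(\sigma):=\sum_{x\in C(\F_{q^k})}\frac{1}{\#I_x}\sum_{h\in F_{x,k}I_x}\chi_\sigma(h),\qquad
L(\sigma,u):=\exp\Big(\sum_{k\geq1}N_k(\sigma)\frac{u^k}{k}\Big).
\end{equation*}
By a theorem of Weil, if $\sigma\neq1$ then $L(\sigma,u)$ is a polynomial with coefficients in $\Z[\mu_{\#H}]$. Moreover $P_{C'}=P_C\prod_{\sigma\neq1}L(\sigma,u)^{\dim\sigma}$.

\begin{lemma}\label{criterion}
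Let $S$ be the set of non-trivial irreducible $\sigma$ with $L(\sigma,u)\not\equiv1 \pmod{\p}$.
\begin{enumerate}
\item We have $\gamma(C')\geq\sum_{\sigma\in S}\dim\sigma$.
\item If $\sigma\neq1$ and $N_1(\sigma)\not\equiv0\pmod{\p}$, then $\sigma\in S$.
\item If $H$ is an $\ell$-group, $\sigma\neq1$, and $N_k(\sigma)\notin pkR$ for some $k$, then $\sigma\in S$.
\end{enumerate}
\end{lemma}

\textbf{Proof. }Part 1 follows from (\ref{manin}) and the factorization of $P_{C'}$. Part 2 holds because $N_1(\sigma)$ is the coefficient of $u$ in $L(\sigma,u)$. For part 3, suppose that $\sigma\notin S$. Then $L(\sigma,u)\in1+puR[u]$. Since $p^j/j\in pR$ for all $j\geq1$, we get $\log L(\sigma,u)\in pR[[u]]$. This means that $N_k(\sigma)\in pkR$ for all $k$. $\blacksquare$

\section{Harmonic analysis on compact $\ell$-adic groups}

\subsection{The orbit method}\label{sec-orbit}

Let $\s\neq0$ be a semisimple Lie algebra over $\Q_\ell$, of dimension $d$ and absolute rank $r$, with Killing form $\langle\,,\rangle$. Fix a lattice $\Lambda\subset\s$ with $[\Lambda,\Lambda]\subset\ell^3\Lambda$. For $X\in\Lambda$ we write $\exp X$ for the automorphism $\exp(\ad X)$ of $\s$.

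Then $G:=\exp\Lambda$ is an open subgroup of $\Aut(\s)$ and a uniform pro-$\ell$ group; in particular it is torsion-free (cf. \cite{DDMS}, Ch. 4 and 9). We denote its action on $\s$ by $\Ad$. The subgroups $G_n:=\exp(\ell^n\Lambda)$ are normal, and $\exp$ identifies the cosets of $\ell^n\Lambda$ with the cosets of $G_n$. The group $G_1$ is the set of $\ell$-th powers, and $G/G_1\simeq(\Z/\ell\Z)^d$.

Let $D$ be the group of continuous characters of $\ell\Lambda$. For $n\geq1$ let $D_n\subset D$ be the subgroup of characters trivial on $\ell^n\Lambda$. Fix a character $\psi$ of $\Q_\ell$ with kernel $\Z_\ell$. Every element of $D$ has the form $X\mapsto\psi(\langle\eta,X\rangle)$ with $\eta\in\s$.

We use Kirillov's character formula in the following weak form, which is valid for all $\ell$. The result goes back to Howe (\cite{Ho}); see \cite{BS}, which includes the case $\ell=2$.

\begin{theorem}\label{kirillov}
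\textbf{(Howe; Boyarchenko, Sabitova) }There is a surjection $\sigma\mapsto\Omega_\sigma$, from the continuous irreducible complex representations of $G$ to the $G$-orbits in $D$, such that
\begin{equation*}
\chi_\sigma(\exp X)=\frac{\dim\sigma}{\#\Omega_\sigma}\sum_{\xi\in\Omega_\sigma}\xi(X)\qquad\text{for all }X\in\ell\Lambda.
\end{equation*}
\end{theorem}

\begin{lemma}\label{sizes}
\begin{enumerate}
\item We have $\dim\sigma\geq(\#\Omega_\sigma)^{1/2}$. If $\Omega_\sigma\subset D_n$, then $\sigma$ factors through $G/G_n$.
\item Every $G$-orbit in $D_n$, or in $\ell\Lambda/\ell^n\Lambda$, has at most $\ell^{n(d-r)}$ elements.
\end{enumerate}
\end{lemma}

\textbf{Proof. }The average of $|\chi_\sigma|^2$ over $G_1$ is a positive integer. By Theorem \ref{kirillov} it equals $(\dim\sigma)^2/\#\Omega_\sigma$. If $\Omega_\sigma\subset D_n$, then $\chi_\sigma=\dim\sigma$ on $G_n$. This proves part 1.

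An element of $D_n$ or of $\ell\Lambda/\ell^n\Lambda$ is represented by some $\eta\in\s$. The centralizer $\mathfrak{z}$ of $\eta$ has dimension at least $r$. The given element is fixed by $G_n$ and by $\exp(\mathfrak{z}\cap\Lambda)$. As $\mathfrak{z}\cap\Lambda$ is saturated in $\Lambda$, the latter group has image of order at least $\ell^{nr}$ in $G/G_n$. $\blacksquare$

\subsection{Two non-vanishing lemmas}

The first lemma is the usual uncertainty principle, which holds in characteristic $p$.

\begin{lemma}\label{uncertainty}
Let $A$ be a finite abelian group of order prime to $p$. Let $z\in\Fb[A]$ be non-zero, with at most $s$ non-zero coefficients. Then $\theta(z)\neq0$ for at least $\#A/s$ characters $\theta:A\rightarrow\Fb^{\times}$.
\end{lemma}

\textbf{Proof. }The number of such $\theta$ is the dimension of the ideal generated by $z$. Choose a basis of this ideal consisting of translates of $z$. The supports of the basis elements must cover $A$. $\blacksquare$

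\bigskip

The second lemma is a case of $\ell$-adic stationary phase (cf. \cite{He}). We write $\|\cdot\|$ for the sup norm on $\Q_\ell^e$ and for the Gauss norm on restricted power series.

\begin{lemma}\label{phase}
Let $Q$ be a non-degenerate quadratic form on $\Q_\ell^e$. There are $\delta>0$ and $j_0$ with the following property. If $f$ is a restricted power series in $e$ variables over $\Q_\ell$ with $\|f-f(0)-Q\|<\delta$, and $j\geq j_0$, then
\begin{equation*}
\mathcal{I}:=\int_{\Z_\ell^e}\psi(\ell^{-j}f(Y))\,dY
\end{equation*}
is a unit of $R$.
\end{lemma}

\textbf{Proof. }Let $B(T,Y)=Q(T+Y)-Q(T)-Q(Y)$. Choose $\delta$ so that $\|B(T,\cdot)\|\geq\delta\|T\|$ for all $T$. By the contraction principle, the gradient of $f$ vanishes at some point of $\Z_\ell^e$. Translating this point to the origin, we may assume that $f=f(0)+Q+E$, where $\|E\|<\delta$ and $E$ has no terms of degree less than $2$. We have:
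\begin{equation*}
\mathcal{I}\,\overline{\mathcal{I}}=\int_{\Z_\ell^e}\int_{\Z_\ell^e}\psi\big(\ell^{-j}(f(Y+T)-f(Y))\big)\,dY\,dT.
\end{equation*}

Fix $T\neq0$. As a series in $Y$, the difference $E(Y+T)-E(Y)$ has norm at most $\|E\|\,\|T\|<\|B(T,\cdot)\|$. Hence the map $Y\mapsto f(Y+T)-f(Y)$ sends the Haar measure of $\Z_\ell^e$ to the uniform measure on the coset $f(T)-f(0)+B(T,\Z_\ell^e)$. The inner integral therefore vanishes unless $T$ lies in the lattice
\begin{equation*}
M_j:=\{T\in\Z_\ell^e: B(T,\Z_\ell^e)\subset\ell^j\Z_\ell\}.
\end{equation*}
For $T\in M_j$ we have $\|T\|\leq\delta^{-1}\ell^{-j}$. Thus $|f(T)-f(0)|\leq\max(\|Q\|,\delta)\,\delta^{-2}\ell^{-2j}$, which is at most $\ell^{-j}$ if $j_0$ is large. The inner integral is then equal to $1$.

So $\mathcal{I}\,\overline{\mathcal{I}}$ is the volume of $M_j$, which is a power of $\ell$. Both $\mathcal{I}$ and $\overline{\mathcal{I}}$ belong to $\Z[1/\ell,\mu_{\ell^\infty}]\subset R$, so they are units. $\blacksquare$

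\subsection{Measures with an isolated orbit}

For a measure $\nu$ on $\ell\Lambda$ and $\xi\in D$ we set $\widehat{\nu}(\xi):=\int\xi\,d\nu$.

\begin{proposition}\label{fourier}
Let $\nu$ be a measure on $\ell\Lambda$ whose values on compact open sets lie in $\Z[1/\ell]$. Let $\mathcal{O}$ be the $G$-orbit of an element $X_*\in\ell\Lambda$, and let $\omega$ be the invariant probability measure on $\mathcal{O}$. Assume that $\nu=a\omega$ on a neighborhood of $\mathcal{O}$, with $a\in\Z$. Let $\mathfrak{a}$ be an ideal of $R$ not containing $a$, and set
\begin{equation*}
B_n:=\{\xi\in D_n:\widehat{\nu}(\xi)\notin\mathfrak{a}\}.
\end{equation*}
Then there is $c>0$ such that $\#B_n\geq c\,\ell^{nr}$ for all large $n$. If $X_*$ is semisimple, there is $c>0$ such that $\#B_n\geq c\,\ell^{nd}$ for all large $n$.
\end{proposition}

\textbf{Proof. }We first reduce to a statement about $\omega$. Let $\mathcal{O}'$ be a compact open subset of $\mathcal{O}$, and set
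\begin{equation*}
B_n':=\Big\{\xi\in D_n:\int_{\mathcal{O}'}\xi\,d\omega\in R^\times\Big\}.
\end{equation*}
Choose a compact open $V\subset\ell\Lambda$ with $V\cap\mathcal{O}=\mathcal{O}'$ and $\nu=a\omega$ on $V$. For some $n_1$, the characteristic function of $V$ is an $R$-linear combination of the elements of $D_{n_1}$. Hence $a\int_{\mathcal{O}'}\xi\,d\omega$ is an $R$-linear combination of the numbers $\widehat{\nu}(\xi\xi')$, $\xi'\in D_{n_1}$. If $\xi\in B_n'$, one of these numbers is outside $\mathfrak{a}$. Therefore $\#B_n\geq\#B_n'/\#D_{n_1}$ for $n\geq n_1$. It is enough to bound $\#B_n'$ from below for one choice of $\mathcal{O}'$.

For the first assertion take $\mathcal{O}'=\mathcal{O}$. The image of $\omega$ on $\ell\Lambda/\ell^n\Lambda$ is the uniform measure on an orbit. The cardinality of this orbit is a power of $\ell$, and is at most $\ell^{n(d-r)}$ by Lemma \ref{sizes}. Lemma \ref{uncertainty} gives $\#B_n'\geq\ell^{(n-1)d-n(d-r)}=\ell^{nr-d}$.

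Now let $X_*$ be semisimple. Then $\s=\mathfrak{m}\oplus\mathfrak{z}$, where $\mathfrak{m}$ and $\mathfrak{z}$ are the image and the kernel of $\ad X_*$. Put $M=\mathfrak{m}\cap\Lambda$ and $Z=\mathfrak{z}\cap\Lambda$. For $s$ large, $H:=\exp(\ell^s(M\oplus Z))$ is an open subgroup of $G$, and the map
\begin{equation*}
M\times Z\rightarrow H,\qquad (Y,Y')\mapsto\exp(\ell^sY)\exp(\ell^sY'),
\end{equation*}
is a bijection preserving Haar probability measures. Indeed, in logarithmic coordinates divided by $\ell^s$, it is congruent to the identity modulo $\ell$.

Take $\mathcal{O}'=\Ad(H)X_*$. Its mass $\kappa=\omega(\mathcal{O}')$ is the volume of the product of $H$ with the stabilizer of $X_*$. Since $G$ is a pro-$\ell$ group, $\kappa$ is a power of $\ell$. For $\eta\in\Lambda$ and $n\geq 1$, the character $\xi_{\eta,n}(X):=\psi(\ell^{-n}\langle\eta,X\rangle)$ lies in $D_n$, and:
\begin{equation*}
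\int_{\mathcal{O}'}\xi_{\eta,n}\,d\omega=\kappa\int_M\psi\big(\ell^{-(n-2s)}f_\eta(Y)\big)\,dY,\qquad
f_\eta(Y):=\ell^{-2s}\big\langle\eta,\Ad(\exp\ell^sY)X_*\big\rangle.
\end{equation*}

Fix a regular element $\eta_0\in\Lambda$ of a Cartan subalgebra containing $X_*$. The linear term of $f_{\eta_0}$ vanishes, because $[\eta_0,X_*]=0$. Its quadratic term is
\begin{equation*}
Q(Y)=\tfrac12\langle\eta_0,[Y,[Y,X_*]]\rangle=-\tfrac12\langle[\eta_0,Y],[X_*,Y]\rangle,
\end{equation*}
which does not depend on $s$. The form $Q$ is non-degenerate on $\mathfrak{m}$. Indeed the Killing form is non-degenerate on $\mathfrak{m}$, and $\ad\eta_0$ and $\ad X_*$ are commuting, skew-adjoint and invertible on $\mathfrak{m}$. Let $\delta$ and $j_0$ be attached to $Q$ by Lemma \ref{phase}, after choosing a basis of $M$.

The terms of $f_{\eta_0}$ of degree at least $3$ tend to $0$ in Gauss norm as $s\rightarrow\infty$. We can therefore fix $s$, and then $t$, so that $\|f_\eta-f_\eta(0)-Q\|<\delta$ for all $\eta\in\eta_0+\ell^t\Lambda$. By Lemma \ref{phase}, $\xi_{\eta,n}\in B_n'$ for all these $\eta$ and all $n\geq j_0+2s$. (If $X_*=0$ then $M=0$, and this is obvious.)

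Finally, $\xi_{\eta,n}=\xi_{\eta',n}$ if and only if $\langle\eta-\eta',\Lambda\rangle\subset\ell^{n-1}\Z_\ell$. As the Killing form is non-degenerate, we have found at least $c\,\ell^{nd}$ elements of $B_n'$, with $c>0$ independent of $n$. $\blacksquare$

\section{Frobenius classes in $\ell$-adic towers}

\subsection{Normalization of the tower}\label{sec-setting}

Let $U$, $\rho$, $\g$, $\s$ and $X_n$ be as in the introduction, and assume $\s\neq0$. The group $\pi_1(U)$ acts by conjugation on $\g$, hence on $\s$.

\begin{definition}\label{ss}
We say that \textbf{Frobenius elements act semisimply on $\s$} if this is so at every closed point of the compactification of $U$ at which inertia acts on $\s$ through a finite group.
\end{definition}

The $\ell$-adic Lie group $\Aut(\s)$ has Lie algebra $\s$, so the image of $\pi_1(U_{\Fb})$ in it is open. Choose $\Lambda$ as in \ref{sec-orbit}, so small that $G=\exp\Lambda$ is contained in this image. Replace $U$ by the finite \'{e}tale cover defined by the inverse image of $G$ in $\pi_1(U)$, and replace $\F_q$ by the field of constants of this cover. We obtain a homomorphism
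\begin{equation*}
\pi_1(U)\rightarrow G
\end{equation*}
which is surjective on the geometric fundamental group. Let $C$ be the smooth compactification of $U$. We enlarge $U$ so that it contains every point of $C$ with trivial inertia group in $G$. The condition of Definition \ref{ss} is preserved by these changes.

Let $C_n\rightarrow C$ be the Galois cover with group $G/G_n$. It is geometrically connected over $\F_q$. There is an integer $n_0$ such that every element of $\rho(\pi_1(U_{\Fb}))$ congruent to $1$ modulo $\ell^{n+n_0}$ acts on $\s$ through $G_n$. The same holds for the original curve, so $X_{n+n_0}$ covers $(C_n)_{\Fb}$ and:
\begin{equation}\label{compare}
\gamma(X_{n+n_0})\geq\gamma(C_n).
\end{equation}

For $x\in C(\F_{q^k})$ we now denote by $I_x$ and $F_{x,k}I_x$ the inertia group and the Frobenius coset in $G$. For a conjugacy class $\mathcal{C}$ of $G$ we set
\begin{equation*}
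a_k(\mathcal{C}):=\#\{x\in U(\F_{q^k}):F_{x,k}\in\mathcal{C}\}.
\end{equation*}

\subsection{Weights and slopes}

We need the following results of L. Lafforgue (\cite{La}, Th. VII.6) and T. Abe (\cite{Ab}).

\begin{theorem}\label{companions}
\textbf{(Lafforgue, Abe) }Let $\mathcal{V}$ be an irreducible lisse $\overline{\Q}_\ell$-sheaf on $U$ with trivial determinant. The characteristic polynomials of Frobenius on $\mathcal{V}$ have coefficients in one number field. Their roots have all complex absolute values equal to $1$, and are units at every finite place not above $p$. For each embedding $\overline{\Q}\rightarrow\overline{\Q}_p$ there is an irreducible overconvergent $F$-isocrystal on $U$ with the same characteristic polynomials.
\end{theorem}

Each simple factor of $\s\otimes\overline{\Q}_\ell$ is an irreducible representation of $G$ with trivial determinant, so the theorem applies to it.

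\begin{lemma}\label{boundary}
Let $x\in U(\F_{q^k})$ and $y\in(C-U)(\F_{q^k})$. No element of $F_{y,k}I_y$ is conjugate to $F_{x,k}$.
\end{lemma}

\textbf{Proof. }The group $I_y$ is a non-trivial torsion-free pro-$\ell$ quotient of inertia, so it is isomorphic to $\Z_\ell(1)$. Every element of $F_{y,k}I_y$ acts on the line spanned by $\log I_y$ as multiplication by $q^k$. By Theorem \ref{companions}, $q^k$ is not an eigenvalue of $F_{x,k}$ on $\s$. $\blacksquare$

\bigskip

The argument for the next lemma is known; compare \cite{Ko} and \cite{Ts}.

\begin{lemma}\label{jump}
Assume $U=C$. There is a finite non-empty set $\Sigma\subset U(\Fb)$ with the following property. If $x,y\in U(\F_{q^k})$, $x\in\Sigma$, and $F_{y,k}$ is conjugate to $F_{x,k}$, then $y\in\Sigma$.
\end{lemma}

\textbf{Proof. }Let $\mathcal{V}$ be a simple factor of $\s\otimes\overline{\Q}_\ell$, and consider the $F$-isocrystals attached to it by Theorem \ref{companions}. Suppose that each of them has constant Newton polygon. A convergent $F$-isocrystal with constant Newton polygon has a slope filtration (\cite{Ka}; \cite{Ke}, \S4). Since $U$ is proper, convergent and overconvergent $F$-isocrystals coincide. Our isocrystals are irreducible, so each has a single slope, and this slope is $0$ because the determinant is trivial.

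The eigenvalues of Frobenius on $\mathcal{V}$ are then algebraic integers of bounded degree, all of whose conjugates have absolute value $1$. They are thus roots of unity of bounded order. By Chebotarev's theorem the same holds for the eigenvalues of every element of $G$. Then every element of $\Lambda$ acts nilpotently on $\mathcal{V}$, which is absurd.

So one of the isocrystals has non-constant Newton polygon. Let $\Sigma$ be the set of points where its polygon differs from the generic one. This set is finite, by Grothendieck's specialization theorem (\cite{Ka}; \cite{Ke}, \S3). The polygon at $x\in U(\F_{q^k})$ is determined by $k$ and the characteristic polynomial of $F_{x,k}$, which gives the stated property. $\blacksquare$

\subsection{A class with non-zero $p$-adic count}

\begin{proposition}\label{class}
There are an integer $k\geq1$ and a conjugacy class $\mathcal{C}$ of $G$, contained in $G_1$, such that $a_k(\mathcal{C})\notin pk\Z_p$.
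\end{proposition}

\textbf{Proof. }Assume first that $U=C$, and let $\Sigma$ be as in Lemma \ref{jump}. Choose $k_0$ with $\Sigma\subset U(\F_{q^{k_0}})$, choose $j$ with $p^j>\#\Sigma$, and put $k=k_0\ell p^j$. Take $x\in\Sigma$. The element $F_{x,k}$ is an $\ell$-th power, so its class $\mathcal{C}$ is contained in $G_1$. We have $0<a_k(\mathcal{C})\leq\#\Sigma<p^j$, so $a_k(\mathcal{C})\notin pk\Z_p$.

Assume now that $U\neq C$. Let $U_1\subset C_1$ be the inverse image of $U$, and let $s$ be the number of geometric points of $C_1-U_1$. The inertia groups in $G/G_1\simeq(\Z/\ell\Z)^d$ are cyclic and $d\geq3$, so $s\geq2$. For every $k$ we have:
\begin{equation}\label{count}
\#U_1(\F_{q^k})=\ell^d\sum_{\mathcal{C}\subset G_1}a_k(\mathcal{C}).
\end{equation}
Take $k=j!$ with $j$ large. The left hand side equals $q^k+1-\sum_i\alpha_i^k-s$, where the $\alpha_i$ are the reciprocal roots of $P_{C_1}$. As $j\rightarrow\infty$, the number $\alpha_i^k$ tends $\p$-adically to $1$ if $\alpha_i$ is a unit, and to $0$ otherwise. So the left hand side of (\ref{count}) tends to $1-\gamma(C_1)-s\neq0$, while $pk$ tends to $0$. For $j$ large, some term on the right hand side is therefore outside $pk\Z_p$. $\blacksquare$

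\subsection{The growth of the $p$-rank}

\begin{theorem}\label{main}
Let $\ell\neq p$, let $U$ be a smooth geometrically connected curve over a finite field of characteristic $p$, and let $\rho:\pi_1(U)\rightarrow GL_m(\Z_\ell)$ be continuous. Assume that the Lie algebra $\g$ of the geometric monodromy group is not solvable. Let $d$ and $r$ be the dimension and the absolute rank of its semisimple quotient $\s$. There is $c>0$ such that, for all large $n$:
\begin{enumerate}
\item $\gamma(X_n)\geq c\,\ell^{nr/2}$;
\item $\gamma(X_n)\geq c\,\ell^{n(d+r)/2}$, if Frobenius elements act semisimply on $\s$.
\end{enumerate}
\end{theorem}

\textbf{Proof. }By (\ref{compare}) it is enough to prove the bounds for the curves $C_n$. Fix $k$ and $\mathcal{C}$ as in Proposition \ref{class}. For $x\in C(\F_{q^k})$ let $\mu_x$ be the image of the Haar probability measure of $G\times I_x$ under $(g,i)\mapsto gF_{x,k}ig^{-1}$. Put $\mu=\sum_x\mu_x$. This measure is invariant under conjugation, and its values on compact open sets lie in $\Z[1/\ell]$. For every continuous irreducible representation $\sigma$ of $G$ we have
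\begin{equation*}
N_k(\sigma)=\int_G\chi_\sigma\,d\mu.
\end{equation*}

Let $\nu$ be the measure on $\ell\Lambda$ obtained by restricting $\mu$ to $G_1$ and applying $\log$. There are finitely many measures $\mu_x$, and each has compact support. By Lemma \ref{boundary}, this support is disjoint from $\mathcal{C}$ unless $x\in U$ and $F_{x,k}\in\mathcal{C}$. Hence Proposition \ref{fourier} applies, with
\begin{equation*}
\mathcal{O}=\log\mathcal{C},\qquad a=a_k(\mathcal{C}),\qquad\mathfrak{a}=pkR.
\end{equation*}
Under the hypothesis of part 2, the orbit $\mathcal{O}$ consists of semisimple elements. The set $B_n$ of that proposition is a union of $G$-orbits, because $\nu$ is invariant.

Let $\Omega\subset B_n$ be an orbit other than $\{1\}$, and let $\xi\in\Omega$. Choose $\sigma$ with $\Omega_\sigma=\Omega$. Letting $\tau$ run over the characters of $G/G_1$, Theorem \ref{kirillov} gives:
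\begin{equation*}
\dim\sigma\cdot\widehat{\nu}(\xi)=\int_{G_1}\chi_\sigma\,d\mu=\ell^{-d}\sum_\tau N_k(\sigma\otimes\tau).
\end{equation*}
Since $\dim\sigma$ is a power of $\ell$, the left hand side is not in $pkR$. So some twist $\sigma_\Omega=\sigma\otimes\tau$ satisfies $N_k(\sigma_\Omega)\notin pkR$.

The representation $\sigma_\Omega$ has the same restriction to $G_1$ as $\sigma$, so its orbit is again $\Omega$. In particular it is non-trivial, and different orbits give different representations. By Lemma \ref{sizes} it factors through $G/G_n$ and has dimension at least $(\#\Omega)^{1/2}$. Parts 1 and 3 of Lemma \ref{criterion} now give
\begin{equation*}
\gamma(C_n)\geq\sum_{\Omega\subset B_n,\ \Omega\neq\{1\}}(\#\Omega)^{1/2}.
\end{equation*}
The sum is at least $(\#B_n-1)^{1/2}$. By part 2 of Lemma \ref{sizes} it is also at least $(\#B_n-1)\,\ell^{-n(d-r)/2}$. The two estimates of Proposition \ref{fourier} give the two assertions. $\blacksquare$

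\begin{corollary}\label{abelian}
Let $A\rightarrow U$ be an abelian scheme whose geometric $\ell$-adic monodromy group is infinite, of dimension $d$ and absolute rank $r$. Let $X_n$ be the compactified cover of $U_{\Fb}$ trivializing $A[\ell^n]$. Then there is $c>0$ such that $\gamma(X_n)\geq c\,\ell^{n(d+r)/2}$ for all large $n$.
\end{corollary}

\textbf{Proof. }The Lie algebra $\g$ is semisimple by \cite{De}, 3.4.13, so $\s=\g\neq0$. Suppose that an inertia group acts on $\g$ through a finite group. Since $\g$ has trivial center, it acts on the Tate module through a finite group. Then $A$ has potentially good reduction at that point (\cite{ST}). A power of a Frobenius element acts on the Tate module as the Frobenius of an abelian variety over a finite field, hence semisimply. So part 2 of Theorem \ref{main} applies. $\blacksquare$

\bigskip

For the universal elliptic curve over a geometric component of $Y(\ell^2)$ we have $d=3$ and $r=1$. Thus $\gamma(X(\ell^n))\geq c\,\ell^{2n}$ for large $n$.

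\begin{remark}\label{fermat}
The Fermat curves $x^{\ell^n}+y^{\ell^n}=1$ form the tower of a representation of $\pi_1(\mathbb{P}^1-\{0,1,\infty\})$ with geometric monodromy group $\Z_\ell^2$. Suppose that $\ell$ is odd and that $p$ has even order modulo $\ell$. Then $-1$ is a power of $p$ modulo every $\ell^n$, and all these curves are supersingular (\cite{SK}). Their $p$-rank is $0$. Hence Theorem \ref{main} fails for solvable $\g$.
\end{remark}

\section{Counting ordinary forms on modular curves}

In this section $p\geq5$.

\subsection{The curves $X(\ell)$}\label{sec-prime}

Let $\ell>4p$ be a prime with $\ell\nmid p^2-1$. Over $\F_{p^2}$, twist the $\ell$-torsion of the universal elliptic curve by the unramified character sending Frobenius to $p^{-1}$. This gives a geometrically connected model of $X(\ell)$ over $\F_{p^2}$, Galois over the $j$-line with group $H=PSL_2(\F_\ell)$.

For an elliptic curve $E$ over $\F_{p^2}$, with Frobenius endomorphism $\pi_E$, let $h_E\in H$ be the element defined by $p^{-1}\pi_E$ acting on $E[\ell]$. At the cusp, the Tate curve shows that every element of the Frobenius coset is conjugate to $h_\infty=\mathrm{diag}(p,p^{-1})$. Averaging over a Frobenius coset at a finite value of $j$ amounts to summing over twists. Hence, with $q=p^2$:
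\begin{equation}\label{N1}
N_1(\sigma)=\chi_\sigma(h_\infty)+\sum_{E/\F_{p^2}}\frac{\chi_\sigma(h_E)}{\#\Aut_{\F_{p^2}}(E)}.
\end{equation}

Each supersingular $j$-invariant has one model with $\pi_E=p$ and one with $\pi_E=-p$. For these curves $h_E=1$, and by the Eichler--Deuring mass formula their total weight in (\ref{N1}) is $(p-1)/12$. For every other $E$, the element $h_E$ has trace $\pm t/p$ with $0\leq t<2p$. As $\ell>4p$, it is semisimple and non-trivial. These elements, together with $h_\infty$, lie in a set $\mathcal{K}$ of at most $2p+1$ conjugacy classes.

We call a prime $\ell$ \textit{exceptional} if $\ell\leq4p$, if $\ell\mid p^2-1$, or if some class in $\mathcal{K}$ consists of elements of $p$-power order.

\begin{theorem}\label{prime}
The number of exceptional primes $\ell\leq x$ is $O_p(\sqrt{x})$. If $\ell$ is not exceptional, then
\begin{equation*}
\gamma(X(\ell))\geq\frac{(\ell-1)^2}{16p+12}-(\ell-1).
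\end{equation*}
\end{theorem}

\textbf{Proof. }The order of $h_E$ in $H$ is the order of $\pi_E/\overline{\pi}_E$ modulo a prime above $\ell$. The order of $h_\infty$ is that of $p^2$ modulo $\ell$. If $E$ is supersingular and $\pi_E\neq\pm p$, the order is $2$ or $3$. In the other cases we are looking at the order of one of finitely many algebraic numbers $\alpha$, which depend only on $p$ and are not roots of unity.

If $\alpha$ has order $p^j$, then $\ell$ divides the numerator of the norm of $\alpha^{p^j}-1$. This leaves $O_p(p^j)$ possibilities for $\ell$. Also $\ell\equiv\pm1\pmod{p^j}$, which leaves $O(x/p^j)$ possibilities for $\ell\leq x$. Summing the smaller of the two bounds over $j$ proves the first assertion.

Let $\ell$ be non-exceptional, and choose $\varepsilon=\pm1$ with $p\nmid\ell+\varepsilon$. Let $T\subset H$ be a maximal torus of order $(\ell-\varepsilon)/2$. To each character $\theta$ of $T$ with $\theta^2\neq1$ there corresponds an irreducible representation $\sigma_\theta$ of $H$ of dimension $\ell+\varepsilon$. Its character is $\varepsilon(\theta+\theta^{-1})$ on $T-\{1\}$, and it vanishes on the semisimple classes that do not meet $T$. We have $\sigma_\theta\simeq\sigma_{\theta'}$ only if $\theta'=\theta^{\pm1}$.

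By (\ref{N1}), $N_1(\sigma_\theta)=\theta(z)$ for an element of $\Z_{(p)}[T]$, independent of $\theta$, of the form
\begin{equation*}
z=\frac{(p-1)(\ell+\varepsilon)}{12}\,[1]+\sum_h w_h[h].
\end{equation*}
Here $h$ runs over the elements of $T$ whose class is in $\mathcal{K}$, and there are at most $4p+2$ of them. Let $T'$ be the quotient of $T$ by its Sylow $p$-subgroup. None of these $h$ becomes trivial in $T'$, so the image of $z$ in $\F_p[T']$ is non-zero.

Each $\Fb$-valued character of $T'$ is the reduction of exactly $\#T/\#T'$ characters of $T$. By Lemma \ref{uncertainty}, $\theta(z)\not\equiv0\pmod{\p}$ for at least $\#T/(4p+3)$ characters $\theta$. At most two of them satisfy $\theta^2=1$. Parts 1 and 2 of Lemma \ref{criterion} give:
\begin{equation*}
\gamma(X(\ell))\geq(\ell-1)\cdot\frac12\left(\frac{\ell-1}{2(4p+3)}-2\right).\qquad\blacksquare
\end{equation*}

\subsection{The curves $X_0(\ell^n)$}

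These curves are not Galois over the $j$-line, and we use Hecke operators in place of the group. Let $\mathcal{S}_j=S_2(\Gamma_0(\ell^j))$. An eigensystem $\lambda$ of the operators $T_m$, $\ell\nmid m$, is \textit{ordinary} if $\lambda(T_p)$ is a unit at $\p$. The Eichler--Shimura relation gives $P_{X_0(\ell^j)}(u)=\det(1-T_pu+pu^2\,|\,\mathcal{S}_j)$. By (\ref{manin}), $\gamma(X_0(\ell^j))$ is the number of ordinary eigensystems in $\mathcal{S}_j$, counted with multiplicity.

For $\ell\nmid m$ and $\ell^j>4m$, the Eichler--Selberg trace formula (cf. \cite{SV}, \S2) reads:
\begin{align}\label{ES}
\tr(T_m|\mathcal{S}_j)={}&\frac{\ell^{j-1}(\ell+1)}{12}\,\epsilon(m)-\frac12\sum_{t^2<4m}\sum_f h_w\Big(\frac{t^2-4m}{f^2}\Big)\,\beta_{j+v_\ell(f)}(t,m)\\
&-\frac12\sum_{ab=m}\min(a,b)\sum_i\varphi\big(\ell^{\min(i,j-i)}\big)+\sum_{a\mid m}a.\notag
\end{align}
The notation is as follows. We have $\epsilon(m)=1$ if $m$ is a square and $\epsilon(m)=0$ otherwise. The index $f$ runs over the positive integers such that $(t^2-4m)/f^2$ is a discriminant, and $h_w$ is the weighted class number. The integer $\beta_i(t,m)$ is the number of roots of $X^2-tX+m$ modulo $\ell^i$. In the third term, $i$ runs over the integers $0\leq i\leq j$ with $\min(i,j-i)\leq v_\ell(a-b)$.

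\begin{theorem}\label{X0}
Let $\ell\not\equiv0,\pm1\pmod p$. There is $c>0$ such that, for all large $n$, the space $S_2(\Gamma_0(\ell^n))$ contains at least $c\,\ell^{n/2}/n$ ordinary eigensystems that are distinct modulo $\p$. In particular $\gamma(X_0(\ell^n))\geq c\,\ell^{n/2}/n$.
\end{theorem}

\textbf{Proof. }Put $v=v_\ell(p^2-1)$ and take $n>2v+1$. Let $\mathcal{P}$ be the set of primes $s\equiv1\pmod{p\ell^{v+1}}$ with $4p^2s^2<\ell^{n-1}$. By the prime number theorem for arithmetic progressions, $\#\mathcal{P}\geq c\,\ell^{n/2}/n$ for large $n$.

Let $m=p^2$, or $m=p^2ss'$ with $s,s'\in\mathcal{P}$. We subtract formula (\ref{ES}) for $j=n-1$ from the formula for $j=n$. The last terms cancel. The number $\beta_i(t,m)$ is independent of $i$ for $i>v_\ell(t^2-4m)$. Since $4m<\ell^{n-1}$, the second terms also cancel.

In the third term, a factorization $m=ab$ with $p\mid a$ and $p\mid b$ contributes $0$ modulo $p$. For any other factorization we have $\{a,b\}\equiv\{1,p^2\}\pmod{\ell^{v+1}}$, so $v_\ell(a-b)=v$. The sum over $i$ then equals $2\ell^v$ for both values of $j$. We conclude that on $\mathcal{W}=\mathcal{S}_n/\mathcal{S}_{n-1}$:
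\begin{equation*}
\tr(T_m|\mathcal{W})\equiv A\,\epsilon(m)\pmod p,\qquad A:=\frac{\ell^{n-2}(\ell^2-1)}{12}.
\end{equation*}
By hypothesis $A$ is a unit at $p$.

We have $T_{p^2}T_sT_{s'}=T_{p^2ss'}$ if $s\neq s'$, and $T_{p^2}T_s^2=T_{p^2s^2}+sT_{p^2}$. Hence the matrix
\begin{equation*}
\big(\tr(T_{p^2}T_sT_{s'}|\mathcal{W})\big)_{s,s'\in\mathcal{P}}
\end{equation*}
is congruent to $2A$ times the identity. Its rank modulo $p$ is $\#\mathcal{P}$.

On the other hand, $T_{p^2}=T_p^2-p$. So the $(s,s')$ entry is congruent modulo $\p$ to
\begin{equation*}
\sum_\lambda\lambda(T_p)^2\lambda(T_s)\lambda(T_{s'}),
\end{equation*}
where $\lambda$ runs over the eigensystems of $\mathcal{W}$ with multiplicity. Only ordinary $\lambda$ contribute, and each congruence class of them contributes a matrix of rank at most one. There are therefore at least $\#\mathcal{P}$ such classes. $\blacksquare$

\begin{thebibliography}{DDMS}

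\bibitem[Ab]{Ab} T. Abe, \textit{Langlands correspondence for isocrystals and the existence of crystalline companions for curves}, J. Amer. Math. Soc. 31 (2018).

\bibitem[Be]{Be} P. Beelen, \textit{A survey on recursive towers and Ihara's constant}, arXiv:2203.03310.

\bibitem[BS]{BS} M. Boyarchenko, M. Sabitova, \textit{The orbit method for profinite groups and a $p$-adic analogue of Brown's theorem}, Israel J. Math. 165 (2008).

\bibitem[CT]{CT} A. Cadoret, A. Tamagawa, \textit{A uniform open image theorem for $\ell$-adic representations, I, II}, Duke Math. J. 161 (2012) and 162 (2013).

\bibitem[De]{De} P. Deligne, \textit{La conjecture de Weil II}, Publ. Math. IH\'{E}S 52 (1980).

\bibitem[DDMS]{DDMS} J. Dixon, M. du Sautoy, A. Mann, D. Segal, \textit{Analytic pro-$p$ groups}, 2nd ed., Cambridge Univ. Press, 1999.

\bibitem[He]{He} D. Heifetz, \textit{$p$-adic oscillatory integrals and wave front sets}, Pacific J. Math. 116 (1985).

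\bibitem[Ho]{Ho} R. Howe, \textit{Kirillov theory for compact $p$-adic groups}, Pacific J. Math. 73 (1977).

\bibitem[Ih]{Ih} Y. Ihara, \textit{Some remarks on the number of rational points of algebraic curves over finite fields}, J. Fac. Sci. Univ. Tokyo 28 (1981).

\bibitem[Ka]{Ka} N. Katz, \textit{Slope filtration of $F$-crystals}, Ast\'{e}risque 63 (1979).

\bibitem[Ke]{Ke} K. Kedlaya, \textit{Notes on isocrystals}, J. Number Theory 237 (2022).

\bibitem[Ko]{Ko} T. Koshikawa, \textit{Overconvergent unit-root $F$-isocrystals and isotriviality}, Math. Res. Lett. 24 (2017).

\bibitem[La]{La} L. Lafforgue, \textit{Chtoucas de Drinfeld et correspondance de Langlands}, Invent. Math. 147 (2002).

\bibitem[Po]{Po} B. Poonen, \textit{Gonality of modular curves in characteristic $p$}, Math. Res. Lett. 14 (2007).

\bibitem[Ra82]{Ra82} M. Raynaud, \textit{Sections des fibr\'{e}s vectoriels sur une courbe}, Bull. Soc. Math. France 110 (1982).

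\bibitem[Ra00]{Ra00} M. Raynaud, \textit{Rev\^{e}tements des courbes en caract\'{e}ristique $p>0$ et ordinarit\'{e}}, Compositio Math. 123 (2000).

\bibitem[SV]{SV} R. Schoof, M. van der Vlugt, \textit{Hecke operators and the weight distributions of certain codes}, J. Combin. Theory Ser. A 57 (1991).

\bibitem[Se]{Se} J-P. Serre, \textit{Two letters on quaternions and modular forms (mod $p$)}, Israel J. Math. 95 (1996).

\bibitem[ST]{ST} J-P. Serre, J. Tate, \textit{Good reduction of abelian varieties}, Ann. of Math. 88 (1968).

\bibitem[SK]{SK} T. Shioda, T. Katsura, \textit{On Fermat varieties}, T\^{o}hoku Math. J. 31 (1979).

\bibitem[Si]{Si} W. Sinnott, \textit{On a theorem of L. Washington}, Ast\'{e}risque 147--148 (1987).

\bibitem[St]{St} H. Stichtenoth, \textit{Die Hasse-Witt-Invariante eines Kongruenzfunktionenk\"{o}rpers}, Arch. Math. 33 (1979).

\bibitem[Ta]{Ta} A. Tamagawa, \textit{On the tame fundamental groups of curves over algebraically closed fields of characteristic $>0$}, in: Galois groups and fundamental groups, MSRI Publ. 41, 2003.

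\bibitem[Ts]{Ts} N. Tsuzuki, \textit{Constancy of Newton polygons of $F$-isocrystals on Abelian varieties and isotriviality of families of curves}, J. Inst. Math. Jussieu 20 (2021).

\end{thebibliography}

\end{document}
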